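# The complexity of homomorphism indistinguishability over minor-closed classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that homomorphism indistinguishability is undecidable over every graph class that excludes a minor and has unbounded treewidth. Hence, over a proper minor-closed class, it is decidable if and only if the class has bounded treewidth. This answers a question of Seppelt. We also construct a minor-closed class of bounded treewidth over which the problem is equivalent to polynomial identity testing, answering a question of Černý and Seppelt. Together with known upper bounds, these results give a complexity trichotomy for all minor-closed classes.

## 1. Introduction

Graphs are finite and simple. For a class $\mathcal F$, write $G\equiv_{\mathcal F}G'$ if $\hom(F,G)=\hom(F,G')$ for all $F\in\mathcal F$. Let $\mathrm{HomInd}(\mathcal F)$ be the problem of deciding this relation.

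Abramsky, Jakl and Paine [1] showed that every class $\mathcal F$ closed under isomorphisms, disjoint unions and summands has a comonad $\mathbb D_{\mathcal F}$ for which $\equiv_{\mathcal F}$ is isomorphism of cofree coalgebras. The comonads that motivated their work come from model-comparison games, which supply decision procedures. Their general construction does not say when such a procedure exists. We settle this for all minor-closed classes.

### Previous results

- Over all graphs, $\equiv_{\mathcal F}$ is isomorphism (Lovász [11]).
- Over planar graphs, it is quantum isomorphism (Mančinska and Roberson [12]), which is undecidable [3, 20].
- Over every $\mathsf{CMSO}_2$-definable class of bounded treewidth, and so over every minor-closed class of bounded treewidth, it is in $\mathsf{coRP}$ (Seppelt [19]).
- Černý and Seppelt [6] reduced these bounded-treewidth problems to polynomial identity testing (PIT). They found a PIT-complete example, which is not minor-closed, and asked for an analogous result for minor-closed classes.

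Seppelt noted that the planar graphs were the only minor-closed class known to give an undecidable problem. He asked whether, for proper minor-closed classes, decidability is equivalent to bounded treewidth [19, Question 10.1 of the arXiv version].

A positive answer implies the weak Roberson conjecture [16], that $\equiv_{\mathcal F}$ is not isomorphism when $\mathcal F$ excludes a minor. Neuen and Seppelt [14] proved that conjecture for vortex-free classes. Kristjánsson, Moore, Neuen, Roberson, Seppelt and Young [10] recently proved it in general. I know their working paper only through the account in [7], and nothing from it is used here.

### New results

The *solution group* $\Gamma(L)$ of a linear system $L$ over $\mathbb F_2$ is generated by the variables and a central element $J$, all squaring to $1$. For each equation $\sum_{x\in V}x=b$, the variables in $V$ commute and have product $J^b$. Slofstra [20, 21] proved that the halting problem many-one reduces to deciding whether $J=1$ in $\Gamma(L)$.

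**Theorem 1.** For every $t$ there is an algorithm that, given $L$, constructs graphs $G_0,G_1$ with the following properties.

1. If $J\ne1$, then $\hom(F,G_0)=\hom(F,G_1)$ for every $K_t$-minor-free graph $F$.
2. If $J=1$, then $\hom(F,G_0)>\hom(F,G_1)$ for every $K_t$-minor-free graph $F$ of sufficiently large treewidth.

Consequently, $\mathrm{HomInd}(\mathcal F)$ is $\Pi^0_1$-hard for every class $\mathcal F$ that excludes a minor and has unbounded treewidth.

No closure or definability assumption on $\mathcal F$ is needed. The theorem applies to toroidal graphs, apex graphs, $K_t$-minor-free graphs for $t\geq5$, cubic planar graphs, and any infinite set of square grids. "Minor" cannot be replaced by "topological minor", because the graphs with no topological $K_5$ give isomorphism [14].

**Theorem 2.** There is a class $\mathcal C$ of treewidth at most $12$, closed under minors and disjoint unions, such that PIT reduces to $\mathrm{HomInd}(\mathcal C)$ by a deterministic polynomial-time many-one reduction.

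Minor-closed classes have decidable membership, so their problems lie in $\Pi^0_1$. Combining the theorems with [6, 11, 19] gives the classification.

**Corollary 3.** For a minor-closed class $\mathcal F$, exactly one of the following holds.

1. $\mathcal F$ has bounded treewidth, and $\mathrm{HomInd}(\mathcal F)$ is in $\mathsf{coRP}$.
2. $\mathcal F$ is proper and has unbounded treewidth, and $\mathrm{HomInd}(\mathcal F)$ is $\Pi^0_1$-complete.
3. $\mathcal F$ contains all graphs, and $\mathrm{HomInd}(\mathcal F)$ is graph isomorphism.

All the problems in case 1 are in $\mathsf P$ if and only if PIT is in $\mathsf P$.

By [1], $\mathcal F$ has bounded treewidth exactly when $\mathbb D_{\mathcal F}$ has a comonad morphism to some pebbling comonad $\mathbb P_k$. This gives a comonadic form of the result.

**Corollary 4.** Let $\mathcal F$ be a proper class closed under minors and disjoint unions. Isomorphism of the cofree $\mathbb D_{\mathcal F}$-coalgebras on finite graphs is decidable if and only if there is a comonad morphism $\mathbb D_{\mathcal F}\Rightarrow\mathbb P_k$ for some $k$.

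Sections 2–4 prove Theorem 1. Section 5, which is independent of them, proves Theorem 2.

## 2. Preliminaries

### 2.1 From linear systems to graphs

All linear systems are over $\mathbb F_2$, and we identify finite sets with vectors. An equation $q$ has a *scope* $V_q$ and reads $\sum_{x\in V_q}x=b_q$. For a set $R$ of equations, put $\partial R=\sum_{q\in R}V_q$.

A *typing* of a graph $F$ in a system $S$ is any map $\psi$ from $V(F)$ to the equations of $S$. It defines a system $S^\psi$ with unknowns $(u,x)$, for $x\in V_{\psi(u)}$, and equations

$$\sum_{x\in V_{\psi(u)}}(u,x)=b_{\psi(u)}\quad\text{for }u\in V(F),$$

$$(u,x)+(v,x)=0\quad\text{for }uv\in E(F),\ x\in V_{\psi(u)}\cap V_{\psi(v)}.$$

We say that $F$ *refutes* $S$ if some $S^\psi$ is inconsistent. If a minor of $F$ refutes $S$, then so does $F$: give each branch set the type of the vertex it represents, and type the remaining vertices arbitrarily.

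The next lemma is a variant of the constructions in [3, 5, 16].

**Lemma 5.** Given $S$ and $m$, one can construct graphs $G_0,G_1$ such that every $m$-colourable $F$ satisfies $\hom(F,G_0)\ge\hom(F,G_1)$, with strict inequality exactly when $F$ refutes $S$.

*Proof.* The vertices of $G_1$ are triples $(q,\alpha,k)$, where $\alpha:V_q\to\mathbb F_2$ satisfies $q$ and $k\in[m]$. Two vertices are adjacent if their last coordinates differ and their assignments agree on common variables. Then

$$\hom(F,G_1)=\hom(F,K_m)\sum_\psi\#\{\text{solutions of }S^\psi\}.$$

Define $G_0$ in the same way with all right-hand sides zero. A consistent system has as many solutions as its homogeneous version, and an inconsistent one has fewer. ∎

### 2.2 Graph minors

We use four standard facts.

- $K_t$-minor-free graphs have bounded chromatic number [8].
- Every graph of sufficiently large treewidth contains a given planar graph as a minor [17].
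- A graph of Euler genus at most $h$ has at most $h$ pairwise disjoint nonplanar subgraphs, by additivity of Euler genus [13].
- Graphs of bounded Euler genus and bounded diameter have bounded treewidth [9].

A graph $H$ is *$h$-almost embeddable* if there is a set $A$ of at most $h$ vertices with $H-A=H_0\cup H_1\cup\dots\cup H_r$, where $r\le h$ and the following hold.

- $H_0$ is embedded in a surface of Euler genus at most $h$.
- The *vortices* $H_1,\dots,H_r$ are pairwise disjoint. They correspond to disjoint closed discs in the surface whose interiors avoid $H_0$.
- The boundary of the $i$th disc meets $H_0$ exactly in $V(H_0)\cap V(H_i)$. If these vertices are $x_1,\dots,x_k$ in cyclic order, then $H_i$ has a path decomposition $X_1,\dots,X_k$ with $x_j\in X_j$ and $|X_j|\le h$.

The *torso* at a node of a tree decomposition is the graph induced on its bag, with each adhesion set at that node made into a clique.

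**Structure theorem** (Robertson and Seymour [18]). For every $t$ there is an $h$ such that every $K_t$-minor-free graph has a tree decomposition whose torsos are $h$-almost embeddable.

A $k$-vertex subgraph of an $h$-almost embeddable graph has $O(hk)$ edges. So its cliques have size bounded in terms of $h$.

**Lemma 6.** For every $h$ there is a $w$ with the following property. Let $H$ be as above and put $X=V(H_1\cup\dots\cup H_r)$. Let $(P_x)_{x\in X}$ be disjoint connected vertex sets in $H-A$ with $P_x\cap X=\{x\}$. Then the subgraph induced on $\bigcup_xP_x$ has a tree decomposition in which every bag is a union of at most $w$ sets $P_x$.

*Proof.* Inside each disc, add to $H_0$ the path $x_1\dots x_k$ and a new hub adjacent to all its vertices. Every edge inside a set $P_x$ belongs to $H_0$. Contract these edges, and delete the vertices of $H_0$ outside $\bigcup_xP_x$.

The resulting graph has Euler genus at most $h$ and is dominated by at most $h$ hubs. Its components have diameter at most $3h$, so it has a tree decomposition of bounded width.

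Remove the hubs from the bags and replace each $x_j$ by $X_j$. The indices of the bags $X_j$ containing a given vortex vertex correspond to a subpath of an added path. We therefore obtain a tree decomposition of the contracted graph with its vortices restored. Finally, replace each $x$ by $P_x$. ∎

### 2.3 Far values

Let $g$ be an $\mathbb F_2$-valued function on a rectangular grid. Call a set $Z$ of grid points *exceptional* for $g$ if $|Z|$ is smaller than both the number of rows and the number of columns, and $g$ agrees on any two adjacent points outside $Z$.

Then $g$ is constant on the union of the rows and columns that miss $Z$. Denote this constant by $g(\infty)$. It does not depend on $Z$, since every row meets every column. It is additive for functions with a common exceptional set.

## 3. The reduction

We place a copy of $L$ at every point of a large grid. If $J=1$, these copies assemble into a planar refutation. If $J\neq1$, a refutation must be nonplanar over every part of the grid, and we show that the structure theorem forbids this.

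Fix $t$. Take $h$ from the structure theorem and $w$ from Lemma 6. Choose $n\ge5$ larger than every clique in an $h$-almost embeddable graph, and put

$$\mu=2h+41w+1,\qquad N=n\mu.$$

We transform $L$ in three steps.

**Step 1: homogenise.** Introduce a variable $j$, and replace each equation $\sum_{x\in V}x=b$ by $\sum_{x\in V}x+bj=0$. For each variable $x$ of $L$, add a variable $x'$ and the equation $x+x'+j=0$. Discard equations with empty scope. Call the result $L'$.

**Step 2: the coarse system.** Call the points of the $N\times N$ grid *sites*, and fix a site $p_0$. At each site $p$ put a private copy of $L'$, whose distinguished variable is $j_p$. Give each grid edge $e$ a variable $y_e$. At $p$, add the *site equation*

$$j_p+\sum_{e\ni p}y_e=\begin{cases}1&p=p_0,\\0&p\ne p_0.\end{cases}$$

**Step 3: thicken.** Replace each coarse variable by a *cable* of four new variables, called *strands*.

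For each coarse equation with $d$ variables, and each cyclic ordering of its $4d$ strands, take an antiprism: two concentric $4d$-cycles joined by a zigzag. This graph is the square of an $8d$-cycle, and it is planar and $4$-connected. Attach the strands to its outer vertices, one per vertex, in the chosen order.

Each antiprism edge is a new private variable. Each antiprism vertex is an equation, whose scope consists of its incident edges and its strand, if it has one. This equation is *located* at the site of the coarse equation.

Mark one vertex in every antiprism that comes from a site equation. The marked equations at $p_0$ have right-hand side $1$, and all other equations have right-hand side $0$. This is the system $S$.

**Proposition 7.** If $J=1$, then some planar graph refutes $S$.

*Proof.* Let $\Gamma'$ be generated by the variables of $L'$, subject to two kinds of relations: each generator squares to $1$, and the product over each scope, in every order, is $1$. Variables in a common scope commute, so $j$ is central. Thus $x\mapsto x$, $J\mapsto j$ defines a homomorphism $\Gamma(L)\to\Gamma'$, and $j=1$ in $\Gamma'$.

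By van Kampen's lemma, in its picture form for solution groups [20], there is a plane multigraph in a disc with these properties:

- its vertices are labelled by equations of $L'$;
- the edges at each vertex are labelled bijectively by the scope of its equation;
- exactly one edge runs to the boundary of the disc, and it is labelled $j$.

Draw the grid in the plane and attach a copy of this picture to each site by its boundary edge. Replace every edge by four parallel strands. Replace every vertex by the antiprism for the cyclic order in which its strands arrive.

We obtain a planar graph typed in $S$, in which the edges at each vertex are labelled bijectively by its scope. Exactly one vertex has right-hand side $1$. Add all vertex equations and, for each edge, the edge equation of its label. The sum is $0=1$. ∎

**Proposition 8.** If $J\ne1$, then no $K_t$-minor-free graph refutes $S$.

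*Proof of Theorem 1, assuming Proposition 8.* Apply Lemma 5 to $S$, with $m$ large enough to colour all $K_t$-minor-free graphs. Proposition 8 gives part 1. If $J=1$, every graph of sufficiently large treewidth has the graph of Proposition 7 as a minor, and so refutes $S$. This gives part 2. ∎

## 4. Proof of Proposition 8

### 4.1 Packets and charges

A *box* is a rectangular subgrid with at least $n$ rows and $n$ columns. For a box $B$, let $S_B$ consist of the equations located in $B$, with the strands of grid edges leaving $B$ erased. A variable of $S_B$ occurs only in equations located in $B$. When we work over $B$, scopes and $\partial$ refer to $S_B$.

For a set $R$ of equations of $S_B$, let $\lambda_R(p)$ be the parity of the number of marked equations in $R$ located at $p$.

**Lemma 9.** Suppose $\partial R\subseteq\bigcup_{q\in Z}V_q$. If adjacent sites $p,p'\in B$ carry no equation of $Z$, then $\lambda_R(p)=\lambda_R(p')$. In particular, $\lambda_R$ is constant when $\partial R=0$.

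*Proof.* No edge of an antiprism at $p$ or $p'$ lies in $\partial R$. So $R$ contains all or none of each such antiprism. A strand of $y_{pp'}$ occurs once in each antiprism of the two site equations, and nowhere else. Its coefficient in $\partial R$ is therefore $\lambda_R(p)+\lambda_R(p')$, and this coefficient is zero. ∎

Let $H$ be a graph with a typing $\psi$ in $S_B$. A vertex is located at the site of its type. A *chain* $f$ is a set of pairs $(u,x)$ with $x\in V_{\psi(u)}$. Put

$$f_u=\{x:(u,x)\in f\},\qquad \pi f=\sum_uf_u.$$

The *support* of $f$ is the set of vertices with $f_u\ne\emptyset$.

A *packet* is a chain $f$ supported on a clique of fewer than $n$ vertices, such that $\pi f=\partial R$ for some $R$. By Lemma 9, the sites of its support form an exceptional set for $\lambda_R$. Define the *charge* of $f$ to be the function

$$\lambda_f=\lambda_R+\lambda_R(\infty):B\to\mathbb F_2.$$

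This does not depend on $R$, because two choices give functions $\lambda_R$ that differ by a constant. Charge is additive on packets supported in a common clique of fewer than $n$ vertices.

If a finite family of packets sums to zero, its total charge is constant, by Lemma 9. A *certificate* is such a family with total charge $1$.

**Lemma 10.** If a $K_t$-minor-free graph refutes $S$, then some typed $h$-almost embeddable graph has a certificate over the whole grid.

*Proof.* Choose equations of $S^\psi$ that sum to $0=1$. Their left-hand sides are chains. Associate the set $\{\psi(u)\}$ with the vertex equation at $u$, and the empty set with each edge equation. In both cases the chain $f$ and the set $R$ satisfy $\pi f=\partial R$ and $\lambda_R(\infty)=0$.

The sum $R^*$ of all these sets has $\partial R^*=0$ and $\lambda_{R^*}(p_0)=1$. Hence $\lambda_{R^*}\equiv1$.

Take the tree decomposition from the structure theorem, and assign each chosen equation to a node whose bag contains its support. For one side $\sigma$ of a tree edge, let $f_\sigma$ and $R_\sigma$ be the sums of the chains and sets assigned to that side.

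The two sides give the same chain, so $f_\sigma$ is supported on the adhesion set. This set has fewer than $n$ vertices, so $\lambda_{R_\sigma}(\infty)$ is defined. It equals $1$ for exactly one side. Orient the edge towards that side.

Let $H$ be the torso at a sink. Take the chains assigned to the sink, together with $f_\sigma$ for each branch $\sigma$ at the sink. These are packets in $H$, and they sum to zero. Each has an associated set $R$ with $\lambda_R(\infty)=0$. Their total charge is therefore $\lambda_{R^*}=1$. ∎

### 4.2 Certificates are not planar

The next lemma is the purpose of the thickening step.

**Lemma 11.** Let $B$ be a box and $p\in B$. There is a map $\rho$ from the variables of $S_B$ to elements of $\Gamma(L)$ squaring to $1$, with these properties.

1. Variables in a common scope have commuting images. For a subset $g$ of a scope, write $\rho(g)$ for their product.
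2. If a packet $f$ is supported within three distinct vertices $u_1,u_2,u_3$, then
$$\rho(f_{u_1})\rho(f_{u_2})\rho(f_{u_3})=J^{\lambda_f(p)}.$$

*Proof.* In the copy of $L'$ at $p$, give $x,x',j_p$ the values $x,xJ,J$. Give all other coarse variables the value $1$. The values in each coarse equation generate, together with $J$, an elementary abelian $2$-group. Their product is $J$ for the site equation at $p$, and $1$ otherwise.

Give one strand of each cable the value of its coarse variable, and give the other strands the value $1$. In each antiprism, solve for the edge values along a spanning tree, inside the corresponding abelian group, so that

$$\rho(V_q)=\begin{cases}J&\text{if }q\text{ is marked and located at }p,\\1&\text{otherwise.}\end{cases}\tag{1}$$

This is possible because, in each antiprism, the prescribed values have the same product as the strands. Property 1 follows.

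For property 2, write $\pi f=\partial R$ and $Z=\{\psi(u_1),\psi(u_2),\psi(u_3)\}$. Each antiprism remains connected after deleting $Z$, and none of its remaining edges lies in $\partial R$. Hence $R=R_0+Z_0$, where $R_0$ is a union of whole antiprisms and $Z_0\subseteq Z$.

For each $q\in Z_0$, add $V_q$ to one set $f_{u_i}$ with $\psi(u_i)=q$. Call the resulting sets $g_1,g_2,g_3$. Their sum is $\partial R_0$, which is a union of whole cables. Each $g_i$ contains at most one strand, whereas a cable has four. Thus

$$g_1+g_2+g_3=\partial R_0=0.$$

So $\lambda_{R_0}$ is constant, and $\lambda_f=\lambda_{Z_0}$. By (1), the product in property 2 equals $J^{\lambda_f(p)}\rho(g_1)\rho(g_2)\rho(g_3)$.

Every variable lies in zero or two of the sets $g_i$. With $a=g_1\cap g_2$, $b=g_2\cap g_3$ and $c=g_3\cap g_1$, we get

$$\rho(g_1)\rho(g_2)\rho(g_3)=\rho(c)\rho(a)\cdot\rho(a)\rho(b)\cdot\rho(b)\rho(c)=1.\qquad∎$$

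**Lemma 12.** If $J\ne1$, then no planar typed graph has a certificate over any box.

*Proof.* We show by induction on $|V(H)|$ that a family of packets with sum zero in a planar graph $H$ has total charge zero. Adding edges preserves packets, so assume that $H$ is maximal planar. If $H$ has at most four vertices, it is a clique, and the claim follows from additivity.

Suppose that $H$ has a separating triangle. Divide the packets between its two sides. The two subfamilies have the same sum $f$, which is a packet on the triangle. Adjoin $f$ to each subfamily and apply induction. Each original subfamily has total charge $\lambda_f$, so the whole family has total charge zero.

Otherwise every triangle bounds a face and $H$ contains no $K_4$. Every clique then lies in a face. By additivity, we may assume that there is exactly one packet, possibly zero, for each face.

Form the plane vertex–face incidence graph. Label the edge from a vertex $u$ to a face with packet $f$ by $\rho(f_u)$, where $\rho$ comes from Lemma 11 for some site $p$. The cyclic product of the labels around $u$ is $\rho(\sum_ff_u)=1$. Around a face it is $J^{\lambda_f(p)}$.

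All these products are central, so contracting a non-loop edge multiplies the products at its ends. Contract a spanning tree. One vertex remains, with product $J^{\sum_f\lambda_f(p)}$. Its edges are noncrossing loops, whose labels cancel from the innermost outwards. So this product is $1$, and the total charge is zero. ∎

### 4.3 Certificates are not almost embeddable

Assume $J\ne1$. By Lemma 10, it suffices to derive a contradiction from a certificate, over the whole grid, in an $h$-almost embeddable graph $H$. Let $A$ and $X$ be as in Section 2.2.

**Restricting to boxes.** For a box $B$, let $H[B]$ be the subgraph induced by the vertices located in $B$. Restrict each packet $f$ to its pairs $(u,x)$ for which $x$ is a variable of $S_B$. The result is a packet of $H[B]$, witnessed by the part of $R$ located in $B$. Its charge is $\lambda_f|_B$: some full row passing through $B$ misses the support of $f$, so the two far values agree.

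Each nonzero restricted packet lies in one component $C$ of $H[B]$. The packets in $C$ sum to zero. Let $\deg C\in\mathbb F_2$ be their total charge. Since charges restrict correctly, we have two rules.

- **(D1)** The degrees of the components of $H[B]$ sum to $1$.
- **(D2)** If $B'\subseteq B$ is a box, then $\deg C$ is the sum of the degrees of the components of $H[B']$ contained in $C$.

By Lemma 12, every component of degree $1$ is nonplanar.

**Roots in the vortices.** Partition the grid into $\mu\times\mu$ *cells*, each of size $n\times n$. A cell $c$ is *bad* if $H[c]$ meets $A$, or if $H[c]-A-X$ is nonplanar. There are at most $2h$ bad cells.

For a good cell $c$, every degree-$1$ component of $H[c]$ meets $X$. Choose one vertex of $X$ from each such component, and call the resulting set $T_c$. By (D1), $|T_c|$ is odd. For bad cells put $T_c=\emptyset$.

For adjacent good cells $c,c'$, call a component $C$ of $H[c\cup c']$ a *link* if it meets $X$. By (D2),

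$$|C\cap T_c|\equiv\deg C\equiv|C\cap T_{c'}|\pmod2.\tag{2}$$

**Decomposing the links.** We construct sets $P_x$ as in Lemma 6 that cover all links. Start with $P_x=\{x\}$. Partition the edges of the cell grid into four matchings, and process these in four rounds.

The links belonging to one matching are disjoint. Each is connected and already contains an assigned vertex. Inside each such link, repeatedly add an unassigned vertex to the set of an assigned neighbour in that link, until the link is covered.

A vertex added in a round lies at cell distance at most one from a vertex that was in its set before that round. In the end, every vertex of $P_x$ lies at cell distance at most four from $x$. So $P_x$ meets at most $41$ cells.

Let $H'$ be the subgraph induced on $\bigcup_xP_x$. It contains every link and every $T_c$. By Lemma 6, it has a tree decomposition in which every bag meets at most $41w$ cells.

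**The contradiction.** Consider a tree edge with adhesion set $\Sigma$. Its two sides partition $V(H')\setminus\Sigma$ into sets $W,W'$ with no edges between them. On the cell grid, define

$$g_W(c)=|T_c\cap W|\bmod2.$$

Let $Z$ consist of the bad cells and the cells meeting $\Sigma$. Then $|Z|<\mu$. For adjacent cells $c,c'\notin Z$, each of their links lies wholly in $W$ or wholly in $W'$. Equation (2) gives $g_W(c)=g_W(c')$.

Hence $g_W(\infty)$ and $g_{W'}(\infty)$ are defined. They sum to $1$, because $|T_c|$ is odd for good cells. Orient the tree edge towards the side with value $1$.

Take a sink, and choose a cell $c$ in a row containing no bad cell and no cell that meets the bag of the sink. The set $T_c$ avoids this bag and has an even number of vertices in every branch at the sink. So $|T_c|$ is even, a contradiction. This proves Proposition 8 and Theorem 1. ∎

## 5. Proof of Theorem 2

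PIT reduces in polynomial time to deciding whether an arithmetic circuit with constant inputs $1$ and binary gates $+,-,\times$ evaluates to zero [2]. By inserting multiplications by $1$, we may assume that fan-out is at most two and that the output gate $o$ is binary. Write $\mathrm{val}(g)$ for the value of a gate $g$.

We construct graphs $G_0,G_1$ such that $G_0\equiv_{\mathcal C}G_1$ exactly when $\mathrm{val}(o)=0$. The difficulty is to control the homomorphism counts from all minors of the graphs that simulate the circuit.

### 5.1 The class

Let $Q$ consist of a clique on nine *core* vertices and four *terminals* $a,b,c,d$. Join the terminals to $3,4,5,6$ core vertices respectively, and add the edges $ab$ and $cd$. Each terminal is determined by its degree. Call $(a,b)$ the *top* and $(c,d)$ the *bottom* of $Q$.

Define *pieces* and *series*, each with an ordered pair of *ends*, recursively.

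- A copy of $Q$ is a piece, whose ends are its top.
- Identifying the second end of one piece with the first end of another gives a series. Its ends are the two remaining ends.
- Identifying the ends of a series with the bottom of a new copy of $Q$ gives a piece. Its ends are the top of the new copy.

The copies of $Q$ are *blocks*. They partition the edges. The block containing the ends of a piece is its *root*.

Let $\mathcal C$ consist of all minors of pieces. It has treewidth at most $12$: use one bag for each block and one three-vertex bag for each series. Any two pieces occur disjointly in a larger piece, so $\mathcal C$ is closed under disjoint unions.

### 5.2 Gadgets and matrices

Give each binary gate $g$ three *ports* $x_g,y_g,z_g$. A *gadget* $\gamma$ is a copy $Q_\gamma$ of $Q$ with a private core. Each of its terminals is either a port or a private vertex called a *ground*.

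Each binary gate $g$ has a left gadget with top $(x_g,y_g)$ and a right gadget with top $(y_g,z_g)$. If the corresponding input $g'$ is binary, the bottom of the gadget is $(x_{g'},z_{g'})$. If the input is constant, the bottom consists of grounds. One further gadget $\omega$ has bottom $(x_o,z_o)$ and grounds at its top.

The vertices of the union of the gadgets are called *types*. Each type lies in a bounded number of gadgets.

Let $\Theta$ be the $9\times9$ all-ones matrix. Fix a rational $9\times8$ matrix $E$ with $E^{\mathsf T}E=I$ and $EE^{\mathsf T}=I-\Theta/9$. For example, take the first eight columns of the reflection exchanging $e_9$ and $\frac13(1,\dots,1)$.

For a binary gate with input values $v,v'$ and ports $x,y,z$, put

$$O(v)=\begin{pmatrix}1&-v\\v&1\end{pmatrix},\qquad U_x=I_8,\qquad U_y=O(v)\otimes I_4,\qquad U_z=O(v)\otimes O(v')\otimes I_2.$$

For ports $p,q$ of this gate, put $M_{pq}=EU_p^{\mathsf T}U_qE^{\mathsf T}$. Each $U_p$ is a positive multiple of an orthogonal matrix. Hence, up to positive factors,

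$$M_{pq}M_{qr}=M_{pr},\qquad M_{pp}=I-\Theta/9.\tag{3}$$

Also $M_{qp}=M_{pq}^{\mathsf T}$, and all row and column sums of $M_{pq}$ vanish.

A top or bottom pair of ports $(p,q)$ has matrix $M_{pq}$. A bottom pair of grounds has matrix $\Theta$. The top of $\omega$ has matrix $\mathrm{val}(o)\Theta$.

The entries of $E^{\mathsf T}M_{xz}E$ include $1,v,v',vv'$. So $1$ and the value of the gate are fixed linear functions of $M_{xz}$. It follows that each gadget $\gamma$ has a rational linear map $W_\gamma$ sending its bottom matrix to a positive multiple of its top matrix. These maps can be chosen from a fixed finite list, independent of the circuit. The reduction uses only this list and never computes the matrices $M_{pq}$.

Write the coefficients of $W_\gamma$ as $W_\gamma(\mathbf i)$, where $\mathbf i=(i_a,i_b,i_c,i_d)\in[9]^4$. After positive scaling they are even integers, bounded in absolute value by an even constant $\kappa$. Choose $\varepsilon_\gamma:[9]^4\times[\kappa]\to\mathbb F_2$ with

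$$\sum_{k\in[\kappa]}(-1)^{\varepsilon_\gamma(\mathbf i,k)}=W_\gamma(\mathbf i).\tag{4}$$

### 5.3 The two graphs

Introduce a binary variable $(\gamma,e)$ for every gadget $\gamma$ and edge $e$ of $Q_\gamma$. The scope of a type consists of the variables of its incident edges. At a type in $Q_\gamma$, let $\sigma_\gamma$ be the sum of its variables belonging to $\gamma$. Distinguish one core type $r_\gamma$ in each gadget.

A vertex of $G_0$ consists of a type, a *label*, and an assignment to the scope of the type, subject to these conditions.

| Type | Label $\ell$ | Equations |
|---|---|---|
| port | in $[9]$ | $\sigma_\gamma+\sigma_{\gamma'}=0$ for all pairs of gadgets containing it |
| ground of $\gamma$ | in $[9]$ | $\sigma_\gamma=0$ |
| $r_\gamma$ | in $[9]^4\times[\kappa]$ | $\sigma_\gamma=\varepsilon_\gamma(\ell)$ |
| other core type of $\gamma$ | in $[9]^4\times[\kappa]$ | $\sigma_\gamma=0$ |

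Two vertices are adjacent if their types are adjacent in a gadget, their assignments agree on common variables, and their labels are *compatible*. Compatibility means the following.

- Two core labels are equal.
- A terminal label equals the corresponding coordinate of a core label.
- There is no condition on two terminal labels.

Define $G_1$ in the same way, with $\varepsilon_\omega+1$ in place of $\varepsilon_\omega$. The two graphs have the same number of vertices, linear in the circuit size, and can be constructed in polynomial time.

### 5.4 Expanding the homomorphism count

Let $F\in\mathcal C$. Adding isolated vertices multiplies both counts by the same positive number. So assume that $F$ is obtained from a piece $P$ by declaring each edge kept, contracted or deleted. A homomorphism $F\to G_0$ is a map on $V(P)$ that sends kept edges to edges and identifies the ends of contracted edges.

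Fix the types $\psi(u)$ and the labels $\ell(u)$. Call the labelling compatible if labels are compatible across kept edges and equal across contracted edges. The possible assignments then solve a linear system in unknowns $(u,\xi)$. It consists of the equations in the table, and of $(u,\xi)+(v,\xi)=0$ for each non-deleted edge $uv$ and common variable $\xi$. Its left-hand sides depend only on $\psi$.

Call a set $z$ of equations a *dependency* if its left-hand sides sum to zero. Let $\mathrm{sgn}(z,\ell)$ be $-1$ raised to the sum of its right-hand sides. By character orthogonality, the number of solutions is $c_\psi\sum_z\mathrm{sgn}(z,\ell)$, where $z$ ranges over dependencies and $c_\psi>0$. Therefore

$$\hom(F,G_0)=\sum_{\psi,z}c_\psi\,\Phi(\psi,z),\qquad\Phi(\psi,z)=\sum_{\ell\text{ compatible}}\mathrm{sgn}(z,\ell).\tag{5}$$

We call $(\psi,z)$ a *term*. The parity arguments in the next lemma follow the idea of Roberson's oddomorphisms [16, 14].

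**Lemma 13.** Each term determines a set of *active* blocks, each assigned to one gadget, with these properties.

1. If $\beta$ is active for $\gamma$, then $\psi$ maps $\beta$ isomorphically onto $Q_\gamma$. No edge of $\beta$ with an end in its core is deleted.
2. For compatible $\ell$, the sign $\mathrm{sgn}(z,\ell)$ is the product of $(-1)^{\varepsilon_\gamma(\ell_\beta)}$ over the active blocks $\beta$. Here $\gamma$ is the gadget of $\beta$, and $\ell_\beta$ is the common label of its core.
3. Let $Y$ be a piece or series in the construction of $P$, with ends $u,v$. Let $\varphi(Y)$ be the set of ports that lie in the gadgets of an odd number of active blocks of $Y$. Then $\varphi(Y)\subseteq\{\psi(u),\psi(v)\}$.

*Proof.* At each vertex, the table equations selected by $z$ add up to a sum of forms $\sigma_\gamma$. Call the vertex *$\gamma$-odd* if $\sigma_\gamma$ occurs in this sum. A vertex of port type is odd for an even number of gadgets.

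For $\xi=(\gamma,rs)$, let $P_\xi$ be the graph on the vertices of types $r,s$ whose edges are those with their $\xi$-equation in $z$. Since $z$ is a dependency, its vertices of odd degree are exactly its $\gamma$-odd vertices.

*Local parities.* We use the following *regions* of $P$, each with a specified boundary:

- a block, bounded by its four terminals;
- a piece or series in the construction, bounded by its ends;
- the union of the blocks outside such a piece, bounded by the ends of that piece;
- $P$ itself, with empty boundary.

A non-boundary vertex of a region has all its edges in that region. A type is *free* for a region if it does not occur on the boundary.

A *$\gamma$-cluster* is a component of the graph formed by the vertices with a core type of $\gamma$ and the non-deleted edges between them. Compatible labellings are constant on clusters.

For a $\gamma$-cluster $D$ and a region $Y$, choose a free core type $r$ of $\gamma$. Let $d_D(Y)$ be the parity of the number of $\gamma$-odd vertices of type $r$ in $D\cap Y$. The handshake lemma in $P_{(\gamma,rs)}$ shows that another free core type $s$ gives the same value.

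The parity $d_D$ is additive when a series is split into its pieces, when a piece is split into its root and series, and when $P$ is split into a piece and the rest. Indeed, each split involves at most four boundary vertices, so some core type is free throughout. Hence $d_D(Y)$ is the sum of $d_D(\beta)$ over the blocks of $Y$.

Call $\beta$ *active for $\gamma$* if $d_D(\beta)=1$ for some $\gamma$-cluster $D$. At least five core types of $\gamma$ are free for $\beta$, so $D$ then contains at least five of the nine core vertices of $\beta$. Thus $D$ and $\gamma$ are unique. Consequently, the sum $d_\gamma(Y)$ of $d_D(Y)$ over all $\gamma$-clusters is the parity of the number of blocks of $Y$ active for $\gamma$.

Now suppose that $Y$ has at most two boundary vertices. Every terminal of $Q_\gamma$ has a free core neighbour. Another use of the handshake lemma gives:

**(∗)** For every free type $r$ of $Q_\gamma$, the number of $\gamma$-odd vertices of type $r$ in $Y$ has parity $d_\gamma(Y)$.

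For a free port, sum (∗) over the gadgets containing it. The sum is even, which proves part 3.

*Active blocks are intact.* Let $\xi=(\gamma,rs)$, and let $e_\xi(Y)$ be the parity of the number of edges of $P_\xi\cap Y$ joining type $r$ to type $s$. If $Y$ has at most two boundary vertices and $r$ or $s$ is free, then summing degrees in (∗) gives $e_\xi(Y)=d_\gamma(Y)$.

Let $\beta$ be active for $\gamma$. Suppose that $rs$ is the image of neither its top edge nor its bottom edge. Apply the last equality to $P$, to the series below $\beta$, and to the region outside the piece rooted at $\beta$. An absent region contributes zero. Subtracting gives $e_\xi(\beta)=d_\gamma(\beta)=1$.

So every edge of $Q_\gamma$ is the image of the top edge, the bottom edge, or a non-deleted edge of $\beta$. The graphs $\beta$ and $Q_\gamma$ have equally many vertices and edges. This proves part 1.

By part 1, the core of an active block is an entire cluster. Hence $d_D(P)=1$ exactly when $D$ is the core of an active block. Computing $d_D(P)$ with the type $r_\gamma$ proves part 2. ∎

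By part 2, passing from $G_0$ to $G_1$ multiplies a term by $(-1)^k$, where $k$ is its number of blocks active for $\omega$.

### 5.5 Evaluating a term

Fix a term. For a piece or series $Y$ with ends $u,v$, define a matrix $f_Y$ indexed by the labels of $u$ and $v$. Its entry is the sum, over compatible extensions of these labels to $Y$, of the product of the signs of the active blocks of $Y$. Thus $\Phi(\psi,z)$ is the sum of the entries of $f_P$.

Let $\mathfrak S$ be the product of one copy of $\mathrm{Sym}(9)$ for each port and ground. It acts on their labels and on the corresponding coordinates of core labels. This action preserves compatibility.

**Lemma 14.** One of the following holds for $Y$.

- **(I)** $\varphi(Y)=\emptyset$, and $f_Y$ is $\mathfrak S$-invariant.
- **(II)** $\varphi(Y)=\{\psi(u),\psi(v)\}$ consists of two distinct ports of one gate, and $f_Y$ is a scalar multiple of $M_{\psi(u)\psi(v)}$.

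Moreover, if $\mathrm{val}(o)=0$ and $Y$ contains a block active for $\omega$, then $f_Y=0$.

*Proof.* We use induction on $Y$.

*Series.* Let $Y$ consist of $Y_1,Y_2$, so that $f_Y=f_{Y_1}f_{Y_2}$ and $\varphi(Y)=\varphi(Y_1)+\varphi(Y_2)$.

If both satisfy (I), so does $Y$. If both satisfy (II), their ports belong to the same gate. Then (3) gives (II) when the outer ports differ, and (I) when they coincide.

If exactly one satisfies (II), Lemma 13(3) forces both ends of the other to have the same port type. Its invariant matrix is a linear combination of $I$ and $\Theta$. Since $M_{pq}$ has zero row and column sums, $Y$ satisfies (II).

*Inactive root.* Let $Y'$ be the series below the root. If there is none, take $f_{Y'}$ to be constantly $1$ and $\varphi(Y')=\emptyset$. We have $\varphi(Y)=\varphi(Y')$, and $f_Y$ is the image of $f_{Y'}$ under an $\mathfrak S$-equivariant linear map. This preserves (I).

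In case (II), Lemma 13(3) shows that the top and bottom have the same two port types $p,q$, possibly in opposite orders. The matrices with zero row and column sums form an absolutely irreducible $\mathrm{Sym}(9)\times\mathrm{Sym}(9)$-module, occurring once in $\mathbb R^9\otimes\mathbb R^9$. By Schur's lemma, the map acts on this module as a scalar, after transposing if the order is reversed. So (II) is preserved.

*Active root.* Let its gadget be $\gamma$, and define $Y'$ as before. By Lemma 13, $\varphi(Y)$ consists of top ports of $\gamma$, and $\varphi(Y')$ consists of bottom ports. Their sum is the set of all ports of $\gamma$. Hence

$$\varphi(Y)=\{\text{top ports of }\gamma\},\qquad\varphi(Y')=\{\text{bottom ports of }\gamma\}.\tag{6}$$

By induction, $f_{Y'}$ is a multiple of the bottom matrix of $\gamma$. This includes the case of grounds, since an invariant function of the labels of two distinct grounds is constant. By (4), $f_Y=W_\gamma f_{Y'}$, which is a multiple of the top matrix.

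This gives (II) for $\gamma\ne\omega$. For $\gamma=\omega$ it gives (I), with $f_Y$ a multiple of $\mathrm{val}(o)\Theta$. The last assertion follows because every step is linear in each of its inputs. ∎

### 5.6 Correctness

If $\mathrm{val}(o)=0$, Lemma 14 shows that every term with a block active for $\omega$ vanishes. All other terms agree for the two graphs. So $G_0\equiv_{\mathcal C}G_1$.

Suppose $\mathrm{val}(o)\ne0$. Define a piece $P^\gamma$ for each gadget by unfolding the circuit. If the bottom of $\gamma$ consists of grounds, $P^\gamma$ is a single block. If the bottom is $(x_g,z_g)$, put a block above the series of the pieces for the left and right gadgets of $g$.

In any term, a piece whose root is active for $\gamma$ has at least as many active blocks as $P^\gamma$ has blocks. This is clear for a bottom of grounds. For a bottom $(x_g,z_g)$, equation (6) shows that $\{x_g,z_g\}$ is the sum of the sets of top ports of the highest active blocks below the root. Only the left gadget of $g$ has $x_g$ in its top, and only the right gadget has $z_g$ there. Both therefore occur among these blocks, and induction applies.

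Take $F=P^\omega$, with every edge kept. In a term with a block active for $\omega$, this count forces that block to be the root and every block to be active. Working downwards, the types of the shared terminals force each block to be active for its intended gadget. By (3) and (4), the term is a positive multiple of $\mathrm{val}(o)$.

At least one such term exists. Type each block by its intended gadget. On each edge, select the equation for its own variable. At each core or ground vertex, select its equation. Each vertex of port type lies in exactly two blocks; select there the equation for their two gadgets. These equations form a dependency in which all blocks are active.

Each of these terms has exactly one block active for $\omega$, so it changes sign in $G_1$. By (5), $\hom(F,G_0)-\hom(F,G_1)$ is a positive multiple of $\mathrm{val}(o)$, and hence nonzero. This proves Theorem 2. ∎

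**Remark.** Theorem 1 needs no closure assumption, but decidability for bounded treewidth needs some hypothesis on the class. There are decidable classes of bounded treewidth with undecidable $\mathrm{HomInd}$ [4].

## References

1. S. Abramsky, T. Jakl, T. Paine. Discrete density comonads and graph parameters. *CMCS*, 2022.
2. E. Allender, P. Bürgisser, J. Kjeldgaard-Pedersen, P. B. Miltersen. On the complexity of numerical analysis. *SIAM J. Comput.* 38, 2009.
3. A. Atserias, L. Mančinska, D. E. Roberson, R. Šámal, S. Severini, A. Varvitsiotis. Quantum and non-signalling graph isomorphisms. *J. Combin. Theory Ser. B* 136, 2019.
4. J. Böker, Y. Chen, M. Grohe, G. Rattan. The complexity of homomorphism indistinguishability. *MFCS*, 2019.
5. J.-Y. Cai, M. Fürer, N. Immerman. An optimal lower bound on the number of variables for graph identification. *Combinatorica* 12, 1992.
6. M. Černý, T. Seppelt. Homomorphism indistinguishability, multiplicity automata equivalence, and polynomial identity testing. *STACS*, 2026. arXiv:2512.13058.
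7. M. Čertík. Minimum orders of clique oddomorphism counterexamples. arXiv:2610.33283.
8. R. Diestel. *Graph Theory*, 5th edition. Springer, 2017.
9. D. Eppstein. Diameter and treewidth in minor-closed graph families. *Algorithmica* 27, 2000.
10. Kristjánsson, Moore, Neuen, Roberson, Seppelt, Young. A proof of the weak Roberson conjecture. Working paper, October 2026, as cited in [7].
11. L. Lovász. Operations with structures. *Acta Math. Acad. Sci. Hungar.* 18, 1967.
12. L. Mančinska, D. E. Roberson. Quantum isomorphism is equivalent to equality of homomorphism counts from planar graphs. *FOCS*, 2020. arXiv:1910.06958.
13. B. Mohar, C. Thomassen. *Graphs on Surfaces*. Johns Hopkins University Press, 2001.
14. D. Neuen, T. Seppelt. Distinguishing graphs by counting homomorphisms from sparse graphs. *LICS*, 2026. arXiv:2601.18602.
15. L. Reggio. Polyadic sets and homomorphism counting. Preprint, 2021. (The source of the counting theorem used in [1].)
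16. D. E. Roberson. Oddomorphisms and homomorphism indistinguishability over graphs of bounded degree. arXiv:2206.10321.
17. N. Robertson, P. D. Seymour. Graph minors V: Excluding a planar graph. *J. Combin. Theory Ser. B* 41, 1986.
18. N. Robertson, P. D. Seymour. Graph minors XVI: Excluding a non-planar graph. *J. Combin. Theory Ser. B* 89, 2003.
19. T. Seppelt. An algorithmic meta theorem for homomorphism indistinguishability. *MFCS*, 2024. arXiv:2402.08989.
20. W. Slofstra. Tsirelson's problem and an embedding theorem for groups arising from non-local games. *J. Amer. Math. Soc.* 33, 2020. arXiv:1606.03140.
21. W. Slofstra. The set of quantum correlations is not closed. *Forum Math. Pi* 7, 2019. arXiv:1703.08618.
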